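\documentclass[11pt]{amsproc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Sd}{\mathcal{S}}
\newcommand{\Si}{\mathcal{S}^{\circ}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dbar}{\overline{\partial}}

\title[Averaged characteristic polynomials and mother bodies]{Averaged characteristic polynomials of complex random matrices and the mother body conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the averaged characteristic polynomial of the normal matrix model, that is, the planar orthogonal polynomial, when the Gaussian potential is perturbed by a harmonic polynomial and by any finite number of macroscopic point charges. The mother body conjecture asserts that its zeros condense on a one-dimensional skeleton of the droplet. So far this has been verified for particular potentials, mostly by Riemann--Hilbert analysis. We prove it for every droplet without holes, subject to an explicit condition on the cut-off when the model requires one. The limit is given by a formula: the exponential size of the polynomial at an interior point is determined by the height of a mountain pass. The limiting zero distribution lives on finitely many analytic arcs, and its density is the jump of the continued Schwarz function. The result covers the Elbau--Felder model with an arbitrary polynomial potential and small area. If the boundary is an analytic Jordan curve we also obtain strong asymptotics inside the droplet. For droplets with holes the formula fails, but we show that every limit point of the zeros is still carried by curves and finitely many points.
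\end{abstract}

\maketitle

\section{Introduction and results}

This paper concerns the averaged characteristic polynomial of a complex Ginibre matrix in the presence of point charges,
\begin{equation}\label{avg}
P_N(z)=\frac{\mathbb{E}\left(\det(z-G_N)\prod_{j=1}^m|\det(G_N-a_j)|^{\gamma_j}\right)}{\mathbb{E}\left(\prod_{j=1}^m|\det(G_N-a_j)|^{\gamma_j}\right)}.
\end{equation}
Here $G_N$ is an $N\times N$ matrix of independent centred complex Gaussians of variance $1/N$. The denominator is the correlation function that Dea\~no and Simm \cite{DS} related to Painlev\'e transcendents for one and two charges. For fixed exponents its bulk asymptotics are now known \cite{WW,BDHK}; see \cite{BYY} for recent work on an exponent of order $N$. By Heine's formula, \eqref{avg} is a planar orthogonal polynomial, and it is through such polynomials that \cite{WW,DS} treat non-integer exponents. With one charge, Green's theorem turns the planar orthogonality into orthogonality on a contour and leads to a $2\times2$ Riemann--Hilbert problem \cite{BBLM}. With $m$ charges the problem has size $m+1$ \cite{LY19}. When the exponents are of order $N$, it has been analysed only in special configurations.

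We work with a class of weights that also contains the normal matrix model with a polynomial potential. Let $V$ be a polynomial, let $a_1,\ldots,a_m$ be distinct points, and put
\begin{equation}\label{weight}
\omega_N(z)=|W_N(z)|^2e^{-N|z|^2}\,\mathbf{1}_{\Sigma}(z),\qquad W_N(z)=e^{NV(z)}\prod_{j=1}^m(z-a_j)^{\gamma_j/2},
\end{equation}
where the exponents depend on $N$ and $\gamma_j/N\to2c_j>0$. The set $\Sigma$ is either the whole plane, in which case we require $\deg V\le2$ and $|V''|<1$, or the closure of a bounded Jordan domain, called the \emph{cut-off}. We leave out the trivial case in which $m=0$ and $\deg V\le1$. Let $P_n$ be the monic orthogonal polynomial of degree $n$ in $L^2(\omega_N)$, where $n/N\to\tau>0$. Taking $V=0$, $\Sigma=\C$ and $n=N$ gives \eqref{avg}. We wish to describe
\[
u_N(z)=\frac1N\log|P_n(z)|\qquad\text{and}\qquad\mu_N=\frac1N\sum_{P_n(y)=0}\delta_y .
\]

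The external potential is
\[
Q(z)=|z|^2-2H(z),\qquad H(z)=\re V(z)+\sum_{j=1}^mc_j\log|z-a_j|.
\]
Let $\sigma$ be its equilibrium measure of mass $\tau$ on $\Sigma$, and $g(z)=\int\log|z-y|\,d\sigma(y)$. There is a constant $\ell$ such that
\begin{equation}\label{D}
D(z):=\tfrac12\big(Q(z)+\ell\big)-g(z)
\end{equation}
is non-negative on $\Sigma$ and vanishes on the support of $\sigma$. The \emph{droplet} is the compact set $\Sd=\{z\in\Sigma:D(z)=0\}$. We always assume that it lies in the interior of $\Sigma$. Then $d\sigma=\pi^{-1}\mathbf{1}_{\Sd}\,d^2z$ and $g\in C^1(\C)$; see \cite{ST,HM} for these facts. We write $\Si$ for the interior of the droplet and $\Omega=\C\setminus\Sd$. A \emph{hole} is a bounded component of $\Omega$. Every hole contains a charge, since otherwise $D$ would be positive and subharmonic in it, with zero boundary values. The \emph{Schwarz function}
\begin{equation}\label{schwarz}
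s(w)=V'(w)+\sum_{j=1}^m\frac{c_j}{w-a_j}+\int\frac{d\sigma(y)}{w-y},\qquad w\in\Omega,
\end{equation}
is meromorphic in $\Omega\cup\{\infty\}$ and has boundary values $\overline w$ on $\partial\Sd$.

Outside the droplet and near its boundary, $P_n$ is well understood thanks to Hedenmalm and Wennman \cite{HW}; see also \cite{Hed}. The zeros, however, lie in the interior. There $|P_n|$ is exponentially smaller than $e^{Ng}$, and $L^2$ approximation loses track of it. The \emph{mother body conjecture} goes back to \cite{TBAZW} and to Elbau's thesis \cite{Elb}. It states that $\mu_N$ converges to a measure on a system of arcs, along which the analytic continuation of $s$ is cut. This measure should have the same potential as $\sigma$ outside the droplet, so that it is a mother body in the sense of potential theory \cite{Gus}. Even the existence of such a positive measure is not obvious.

To our knowledge the conjecture has been established only case by case. The ellipse is classical, since $P_n$ is then a Hermite polynomial. One charge was treated by Balogh, Bertola, Lee and McLaughlin \cite{BBLM}, and two symmetric charges by Kieburg, Kuijlaars and Lahiry \cite{KKL}. Cubic and monomial $V$ were treated by Bleher and Kuijlaars \cite{BK}, Kuijlaars and L\'opez \cite{KL} and Bleher and Silva \cite{BS}, after replacing the cut-off inner product by a form defined through contour integrals. Related results concern lemniscate potentials \cite{BGM} and several charges with fixed exponents \cite{LY23}, which do not deform the droplet. In each of these works the curves have to be identified before the asymptotic analysis can start. Our method finds them in the course of the proof.

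\subsection{The mountain pass formula}
Formula \eqref{D} defines $D$ on the whole plane. For $z\in\Si$ consider the function
\begin{equation}\label{E}
E_z(w)=\tfrac12|z-w|^2-D(w),\qquad w\in\C.
\end{equation}
It has a strict local minimum at $w=z$, with value $0$, and it takes negative values elsewhere. The height of the lowest pass leading from $z$ to these values is
\begin{equation}\label{rho}
\rho(z)=\inf\Big\{\max_{w\in\pi}E_z(w)\ :\ \pi\text{ is a path from }z\text{ to a point where }E_z<0\Big\}.
\end{equation}
We set $\rho=0$ outside $\Si$. When there is a cut-off we need it not to be too close to the droplet, in the sense that
\begin{equation}\label{cutoff}
\rho(z)<\min_{w\in\partial\Sigma}\Big(\tfrac12|z-w|^2+D(w)\Big)\qquad\text{for all }z\in\Si .
\end{equation}
If $\Sigma=\C$ this condition is void.

\begin{theorem}[Mountain pass formula]\label{th:main}
Suppose that the droplet has no holes and that \eqref{cutoff} holds. Then, as $N\to\infty$,
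\[
\frac1N\log|P_n|\longrightarrow g-\rho\quad\text{in }L^1_{\mathrm{loc}}(\C),\qquad\mu_N\longrightarrow\mu:=\frac1{2\pi}\Delta(g-\rho)\quad\text{weakly}.
\]
\end{theorem}
\begin{proof}
See Section \ref{se:bounds}.
\end{proof}

No symmetry is assumed, and the number of charges is arbitrary. The droplet may be disconnected, and its boundary may have cusps or double points. The next result says that $\mu$ has the predicted form.

\begin{theorem}[Mother body]\label{th:body}
Under the hypotheses of Theorem \ref{th:main}, $\mu$ is a positive measure of mass $\tau$ on $\Sd$, and its logarithmic potential equals $g$ on $\overline\Omega$. Its support is a finite union of arcs, analytic except possibly at their endpoints. The Schwarz function is algebraic, and off the support
\[
\xi(z)=V'(z)+\sum_{j=1}^m\frac{c_j}{z-a_j}+\int\frac{d\mu(y)}{z-y}
\]
is a branch of this algebraic function. If $\xi_\pm$ are its boundary values on the arcs, then
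\[
d\mu=\frac1{2\pi}\,|\xi_+-\xi_-|\,|dz| .
\]
\end{theorem}
\begin{proof}
See Section \ref{se:body}.
\end{proof}

\begin{remark}
The critical points of $E_z$ other than $z$ are the solutions of $s(w)=\overline z$ in $\Omega$. Formula \eqref{rho} selects one of them, the \emph{pass} $w(z)$, and $\xi(z)=\overline{w(z)}$. The zeros condense where the pass jumps from one solution to another. The mother body is sometimes also expected to be a tree. We do not address that question.
\end{remark}

\subsection{Polynomial potentials}
Without charges there are no holes, so only \eqref{cutoff} has to be checked. It holds in the setting of Elbau and Felder \cite{EF}, for which Elbau formulated the conjecture.

\begin{corollary}\label{cor:elbau}
Let $m=0$ and let $V$ be any non-zero polynomial with $V(0)=V'(0)=0$ and $|V''(0)|<1$. Suppose that $0$ is an interior point of the cut-off $\Sigma$, and that $Q>0$ on $\Sigma\setminus\{0\}$. Then there is $\tau_0>0$ such that the conclusions of Theorems \ref{th:main} and \ref{th:body} hold for all $\tau<\tau_0$.
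\end{corollary}
\begin{proof}
See Section \ref{se:body}.
\end{proof}

\subsection{Strong asymptotics inside the droplet}
For smooth droplets the $o(N)$ error in $\log|P_n|$ can be reduced to $o(1)$.

\begin{theorem}\label{th:strong}
In addition to \eqref{cutoff}, suppose that $\Sd$ is the closure of a Jordan domain with regular analytic boundary, that $n=\tau N$ and that $\gamma_j=2Nc_j$. Let $\phi$ map $\Omega$ conformally onto $\{|\zeta|>1\}$, with $\phi(w)\sim w/r$ at infinity and $r>0$. Then, locally uniformly for $z\in\Si$ outside a finite union of arcs and points,
\[
|P_n(z)|=\left|\frac{r\,\phi'(w)}{\phi(w)^2\,s'(w)}\right|^{1/2}e^{N(g(z)-\rho(z))}\,(1+o(1)),\qquad N\to\infty,
\]
where $w=w(z)$ is the pass.
\end{theorem}
\begin{proof}
See Section \ref{se:strong}.
\end{proof}

\subsection{Droplets with holes}
The hypothesis of Theorem \ref{th:main} on holes cannot be dropped. For a single charge at the origin and $V=0$ we have $P_n(z)=z^n$, while $g$ is constant in the hole of the annular droplet. When there are holes we do not identify the limit, or prove that it is unique. We can still show that the zeros condense on a one-dimensional set.

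\begin{theorem}\label{th:holes}
Let $\Sigma=\C$, with no assumption on the topology of the droplet, and let $\mu$ be a weak limit point of $\mu_N$. Its logarithmic potential equals $g$ on the unbounded component of $\Omega$, and its Cauchy transform satisfies a non-trivial polynomial equation almost everywhere. Moreover $\mu$ is carried by a finite set together with countably many $C^1$ arcs.
\end{theorem}
\begin{proof}
See Section \ref{se:holes}.
\end{proof}

The proof of Theorem \ref{th:main} uses $P_n$ together with the Cauchy transform of $\overline{P_n}\omega_N$. This pair is the basis of the $\dbar$-problem of Its and Takhtajan \cite{IT} and of Hedenmalm's approach \cite{Hed}. The Cauchy transform is large where $P_n$ is small, so elementary estimates for it are sharp. A local version of the Green's theorem argument of \cite{BBLM,WW,DS} then writes $P_n(z)$ as an integral of this transform over an arbitrary loop around $z$. The best loop crosses the pass, and a rescaling argument shows that its contribution does not cancel.

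Section \ref{se:op} contains the estimates for the polynomial and its Cauchy transform. In Section \ref{se:pass} we describe the pass, derive the contour representation and prove Theorem \ref{th:main}. Section \ref{se:structure} contains the proofs of Theorems \ref{th:body} and \ref{th:strong} and of Corollary \ref{cor:elbau}. Droplets with holes are the subject of Section \ref{se:holes}.

\section{Planar orthogonal polynomials and their Cauchy transforms}\label{se:op}

In this section holes are allowed, and $\Omega_\infty$ denotes the unbounded component of $\Omega$. We write $x_N\lesssim y_N$ if $x_N\le e^{o(N)}y_N$ uniformly on the set under discussion. The letter $\delta$ denotes positive constants that may change from line to line. The norm $\|\cdot\|$ is that of $L^2(\omega_N)$, and $h_n=\|P_n\|^2$.

We use two standard facts \cite[Theorem 4.1.9]{Hor}. A sequence of subharmonic functions on a domain that is locally uniformly bounded above either tends to $-\infty$ locally uniformly, or has a subsequence converging in $L^1_{\mathrm{loc}}$ to a subharmonic function. If $v_N\to v$ in this sense, then Hartogs' lemma gives $\limsup\sup_K(v_N-f)\le\sup_K(v-f)$ for compact $K$ and continuous $f$. In particular $\limsup v_N(z_N)\le v(z_0)$ whenever $z_N\to z_0$.

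By definition,
\[
e^{2Ng}\omega_N=e^{N(\ell-2D)}\,\mathbf{1}_\Sigma\prod_j|z-a_j|^{o(N)}.
\]
The function $D$ tends to $+\infty$ logarithmically at the charges and, if $\Sigma=\C$, quadratically at infinity. Hence
\begin{equation}\label{decay}
(2+|z|)^{o(N)}e^{2Ng(z)}\omega_N(z)\lesssim e^{N\ell-|z|},\qquad z\in\C .
\end{equation}
Outside any fixed neighbourhood of $\Sd$ the same bound holds with $\ell-\delta$ in place of $\ell$. Next, if $\deg p\le n$ then $\log|p|-(n/\tau)g$ is subharmonic in $\Omega\cup\{\infty\}$. So by the maximum principle
\begin{equation}\label{BW}
|p|\le e^{Ng}\ \text{ on }\Sd\quad\Longrightarrow\quad|p(z)|\le e^{Ng(z)}(2+|z|)^{o(N)}\ \text{ on }\C .
\end{equation}
The sub-mean value inequality for $|p|^2$ on small discs gives $|p|^2\lesssim\|p\|^2e^{N(2g-\ell)}$ on $\Sd$. Therefore
\begin{equation}\label{pointwise}
|p(z)|^2\le\|p\|^2e^{N(2g(z)-\ell)}(2+|z|)^{o(N)},\qquad z\in\C,\quad\deg p\le n .
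\end{equation}

The first lemma is standard in weighted potential theory \cite{ST}.

\begin{lemma}\label{le:outer}
We have $h_n=e^{N\ell+o(N)}$ and $|P_n(z)|\le e^{Ng(z)}(2+|z|)^{o(N)}$. The sequence $u_N$ is precompact in $L^1_{\mathrm{loc}}(\C)$. Every subharmonic limit point $u$ satisfies $u\le g$, with equality on $\overline{\Omega_\infty}$. Along the corresponding subsequence $\mu_N$ converges weakly to $\Delta u/2\pi$, a measure of mass $\tau$ whose logarithmic potential is $u$.
\end{lemma}
\begin{proof}
The function $\log|P_n|-(n/\tau)g$ vanishes at infinity, so its maximum on $\Sd$ is non-negative. By \eqref{pointwise}, $h_n\ge e^{N\ell-o(N)}$. Conversely, take monic polynomials $T_n$ of degree $n$ with zeros in $\Sd$, whose zero counting measures divided by $N$ tend to $\sigma$. Hartogs' lemma gives $|T_n|\lesssim e^{Ng}$ on $\Sd$. By \eqref{BW} and \eqref{decay}, $h_n\le\|T_n\|^2\lesssim e^{N\ell}$. The bound on $P_n$ now follows from \eqref{pointwise}.

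The function $u_N-\frac n{N\tau}g$ is subharmonic in $\Omega_\infty\cup\{\infty\}$, is at most $o(1)$ there, and vanishes at infinity. By the maximum principle all its limit points vanish identically. This gives precompactness, and $u=g$ on $\Omega_\infty$. Equality extends to the boundary because $u$ is upper semicontinuous and $u\le g$. The last assertions follow from $\mu_N=\Delta u_N/2\pi$ and the fact that $u=g$ near infinity.
\end{proof}

We now introduce the Cauchy transform
\[
C_N(w)=\frac1\pi\int\frac{\overline{P_n(y)}\,\omega_N(y)}{w-y}\,d^2y,\qquad\dbar C_N=\overline{P_n}\,\omega_N .
\]
If $\deg q\le n$, then $(q(w)-q(y))/(w-y)$ is a polynomial in $y$ of degree less than $n$. Orthogonality therefore gives
\begin{equation}\label{qC}
q(w)\,C_N(w)=\frac1\pi\int\frac{q(y)\overline{P_n(y)}\,\omega_N(y)}{w-y}\,d^2y .
\end{equation}

\begin{lemma}\label{le:Cupper}
On every compact subset of $\C$ we have $|C_N|\lesssim e^{N(\ell-g)}$.
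\end{lemma}
\begin{proof}
Fix $w_0$ and a small $\varepsilon>0$. Let $\sigma_\varepsilon$ be the restriction of $\sigma$ to the complement of the disc $B(w_0,\varepsilon)$, and let $g_\varepsilon$ be its potential. Since $\sigma$ has bounded density, $g_\varepsilon\le g+\varepsilon$ everywhere. Also $g_\varepsilon\ge g$ on $B(w_0,\varepsilon)$.

Choose monic polynomials $q$ of degree at most $n$, with zeros in $\Sd\setminus B(w_0,\varepsilon)$, whose zero counting measures divided by $N$ tend to $\sigma_\varepsilon$. Then $|q|\ge e^{Ng-o(N)}$ on $B(w_0,\varepsilon/2)$. By Hartogs' lemma and \eqref{BW}, $|q(y)|\le e^{N(g(y)+\varepsilon)}(2+|y|)^{o(N)}$ everywhere. By \eqref{decay}, the right-hand side of \eqref{qC} is $\lesssim e^{N(\ell+\varepsilon)}$ in modulus. Hence $|C_N|\lesssim e^{N(\ell-g+\varepsilon)}$ on $B(w_0,\varepsilon/2)$. Cover the compact set by finitely many such discs, and let $\varepsilon\to0$.
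\end{proof}

It is convenient to absorb the factor $W_N$. Put
\begin{equation}\label{Phi}
\Phi=g+H-\tfrac12\ell=\tfrac12|w|^2-D .
\end{equation}
This function is subharmonic in $\C$ and harmonic in $\Omega\setminus\{a_j\}$, where $2\partial\Phi=s$. On a simply connected set that contains no charge we fix a branch of $W_N$ and define
\begin{equation}\label{fpsi}
f=e^{-N\ell/2}\,W_NP_n,\qquad\psi=e^{-N\ell/2}\,C_N/W_N .
\end{equation}
Then $f$ is holomorphic, and on compact subsets
\begin{equation}\label{sizes}
\partial\overline\psi=f\,e^{-N|w|^2}\mathbf{1}_\Sigma,\qquad|f|\lesssim e^{N\Phi},\qquad|\psi|\lesssim e^{-N\Phi}.
\end{equation}
The next lemma says that the bound on $\psi$ is attained throughout $\Omega_\infty$.

\begin{lemma}\label{le:Clower}
Let $B$ be a sufficiently small disc around a point of $\Omega\setminus\{a_j\}$, and write $\Phi=\re\Lambda$ with $\Lambda$ holomorphic near $\overline B$. There are functions $b_N$, holomorphic near $\overline B$, such that on $\overline B$
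\begin{equation}\label{bN}
\psi=b_N\,e^{-N\Lambda}+O\big(e^{-N(\Phi+\delta)}\big),\qquad|b_N|\lesssim1 .
\end{equation}
If $B\subset\Omega_\infty$, then $\sup_{B'}|b_N|\ge e^{-o(N)}$ for every disc $B'\subset B$.
\end{lemma}
\begin{proof}
We have $|\dbar\psi|\lesssim e^{-N(\Phi+2D)}\mathbf{1}_\Sigma$, and $D$ is bounded below by a positive constant on $\Sigma\cap2B$. If $B$ is small, the oscillation of $\Phi$ on $2B$ is less than this constant. Subtracting from $\psi$ the Cauchy transform of $\mathbf{1}_{2B}\dbar\psi$ gives \eqref{bN}.

Suppose that the last claim fails. Then along a subsequence $|C_N|\le e^{N(\ell-g-\delta)}$ on some disc in $\Omega_\infty$. Consider the set of points of $\Omega_\infty\setminus\{a_j\}$ near which such a bound holds along this subsequence, for some $\delta>0$. It is open and non-empty. It is also relatively closed. Indeed, if $b_N$ is exponentially small on some disc inside $B$ and $|b_N|\lesssim1$ on $B$, then by the two-constants theorem it is exponentially small on compact subsets of $B$. The set is therefore all of $\Omega_\infty\setminus\{a_j\}$.

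In particular $|P_nC_N|\lesssim e^{N(\ell-\delta)}$ on a large circle $|w|=R$. But by Green's theorem and \eqref{decay},
\[
\frac1{2\pi i}\oint_{|w|=R}P_nC_N\,dw=\frac1\pi\int_{|y|<R}|P_n|^2\omega_N\,d^2y=\frac{h_n}\pi\,(1+o(1)).
\]
This contradicts $h_n=e^{N\ell+o(N)}$.
\end{proof}

\section{The mountain pass formula: proofs}\label{se:pass}

\subsection{Geometry of the pass}
By \eqref{Phi},
\begin{equation}\label{E2}
E_z(w)=\Phi(w)-\re(\overline zw)+\tfrac12|z|^2 .
\end{equation}
So $E_z$ is subharmonic in $\C$, of class $C^1$ away from the charges, and harmonic in $\Omega\setminus\{a_j\}$. Since $\nabla D=0$ on $\Sd$, its only critical point in $\Sd$ is $z$. In $\Omega$ we have $2\partial E_z=s(w)-\overline z$.

Clearly $\rho>0$ on $\Si$. There is a point $w$ with $E_z(w)<0$ for all $z\in\Sd$: take it close to a charge or, if $\deg V\ge2$, far out in a direction where $\re V\to-\infty$. Hence $\rho$ is bounded.

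If $\deg V\le1$ then $s(\infty)$ is finite, and we discard the point $z_\infty=\overline{s(\infty)}$. For any other $z\in\Si$, let $K_z$ be the component of $\{E_z<\rho(z)\}$ that contains $z$. We call $z$ \emph{regular} if $\partial K_z$ contains exactly one critical point $w(z)$ of $E_z$, and $s'(w(z))\ne0$. This point is the pass.

\begin{lemma}\label{le:loop}
Let $z\in\Si\setminus\{z_\infty\}$. The set $K_z$ is bounded, and $\partial K_z$ contains a critical point of $E_z$, which lies in $\Omega$. If $z$ is regular, there is a piecewise $C^1$ Jordan curve $\Gamma$ through $w(z)$ with the following properties.
\begin{enumerate}
\item It surrounds $z$, and no charge lies on it or inside it.
\item $E_z>\rho(z)$ on $\Gamma\setminus\{w(z)\}$.
\item Near $w(z)$ it is a straight segment in the direction of steepest ascent of $E_z$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $K=K_z$ and $\rho=\rho(z)$. By \eqref{rho}, $E_z\ge0$ on $K$, so $\overline K$ contains no charge. Since $z\ne z_\infty$, there are $R$ and $c>0$ such that $|\nabla E_z|\ge c$ for $|w|\ge R$. If $K$ contained a point with $|w|>R+\rho/c$, the path of steepest descent from it would stay in $K$ and reach negative values. Hence $K$ is bounded. It is simply connected, by the maximum principle.

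Suppose that $\partial K$ contains no critical point. Then $\overline K$ has a compact neighbourhood $U$ with $E_z>\rho$ on $U\setminus\overline K$. Every path in \eqref{rho} must cross $\partial U$, where the minimum of $E_z$ exceeds $\rho$. This is a contradiction. So there is a critical point on $\partial K$. It differs from $z$, and hence lies in $\Omega$.

Now let $z$ be regular. Near $w(z)$ the set $\{E_z<\rho\}$ consists of two opposite sectors, and at least one of them belongs to $K$. If both did, we could join them in $K$ and obtain a Jordan curve through $w(z)$ on which $E_z\le\rho$. It would enclose one of the two sectors where $E_z>\rho$, contrary to the maximum principle. So exactly one sector belongs to $K$. It follows that $\partial K$ is a Jordan curve with a corner at $w(z)$, and that elsewhere it is of class $C^1$ with $E_z>\rho$ immediately outside it. Take a short segment through $w(z)$ in the direction of steepest ascent. It separates the two sectors. Joining its ends by an arc that runs just outside $\partial K$ gives $\Gamma$.
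\end{proof}

\begin{lemma}\label{le:generic}
Suppose that the droplet has no holes. Then $s$ is algebraic, and there is a closed set $T\subset\Sd$ with the following properties. It is a finite union of analytic arcs and points, it contains $\partial\Sd$, and every point of $\Si\setminus T$ is regular. Locally in $\Si\setminus T$, the critical points of $E_z$ in $\Omega$ are $\overline{\xi_1(z)},\ldots,\overline{\xi_k(z)}$, where the $\xi_i$ are branches of $s$. The critical values are $\frac12|z|^2-v_i(z)$, where the $v_i$ are harmonic, satisfy $2\partial v_i=\xi_i$, and take pairwise distinct values at every point.
\end{lemma}
\begin{proof}
Algebraicity follows from an argument of Aharonov and Shapiro \cite{AS}. Consider polynomials $F(z,\xi)$ of degree at most $d$ in each variable, without constant term, for which $F(z,\overline z)$ is real. They form a real vector space of dimension $(d+1)^2-1$. Cancelling the poles of $F(w,s(w))$ in $\Omega\cup\{\infty\}$ imposes $O(d)$ linear conditions. So for large $d$ there is a non-zero $F$ for which this function is holomorphic. It is real on $\partial\Sd$, and hence constant. Thus $s$ is algebraic.

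From now on let $F$ be the minimal polynomial of $s$. Then $F(z,\overline z)=0$ on the infinite set $\partial\Sd$. So the irreducible polynomials $F(z,\xi)$ and $\overline{F(\overline\xi,\overline z)}$ have infinitely many common zeros, and are proportional. Consequently $s(w)=\overline z$ implies $F(z,\overline w)=0$.

Let $Y$ be the union of the real algebraic curve $\{F(z,\overline z)=0\}$ and finitely many vertical lines. We choose the lines so that $Y$ contains $z_\infty$ and all points where the roots of $F(z,\cdot)$ collide or become infinite, and so that the finitely many components of $\C\setminus Y$ are simply connected. Each component lies in $\Omega$ or in $\Si$. Let $Z$ be one of the latter kind. The roots $\xi_i(z)$ are holomorphic and distinct in $Z$.

For each $i$, consider the set of $z\in Z$ for which $w=\overline{\xi_i(z)}$ lies in $\Omega$ and solves $s(w)=\overline z$. It is open by the open mapping theorem, which also shows that $s'(w)\ne0$ there, since the roots are distinct. It is closed in $Z$, because $w\to\partial\Sd$ would force $z\to\partial\Sd$. So it is empty or equal to $Z$. For the indices of the second kind put
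\[
v_i(z)=\re\big(z\,\xi_i(z)\big)-\Phi\big(\overline{\xi_i(z)}\big).
\]
By \eqref{E2} the critical value is $\frac12|z|^2-v_i(z)$, and stationarity gives $2\partial v_i=\xi_i$.

A root of this kind can be unbounded in $Z$ only as $z\to z_\infty$. Since $s(w)-s(\infty)\sim(\tau+\sum c_j)/w$, at most one root behaves in this way, and for it $v_i\to-\infty$. In all other cases Puiseux's theorem shows that, near any $z_0\in\overline Z$, $v_i$ is the real part of a convergent power series in a root of $z-z_0$. As $\xi_i\ne\xi_j$, each set $\{v_i=v_j\}$ with $i\neq j$ therefore consists of finitely many analytic arcs. Let $T$ be the union of $Y\cap\Sd$ and all these arcs. At a point of $\Si\setminus T$ the critical points of $E_z$ are non-degenerate and have distinct critical values. By Lemma \ref{le:loop} such a point is regular.
\end{proof}

\subsection{A contour representation}
If $\Sigma=\C$, put $\chi=1$. Otherwise let $\chi$ be a smooth function supported in the interior of $\Sigma$, and equal to $1$ on $\Sigma$ except in a thin neighbourhood of $\partial\Sigma$.

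\begin{lemma}\label{le:green}
Let $\Gamma$ be a positively oriented, piecewise $C^1$ Jordan curve bounding a domain $U$ whose closure contains no charge. For $z\in U\cap\Sd$ put $k_z(w)=e^{N(z-w)\overline w}f(w)/(w-z)$. Then
\begin{equation}\label{green}
\begin{split}
2\pi i\,f(z)={}&-N\oint_\Gamma e^{Nz\overline w}\,\overline{\psi(w)}\,d\overline w+\oint_\Gamma\chi\,k_z\,dw\\
&-\int_U\Big(\dbar\chi+N(\mathbf{1}_\Sigma-\chi)(w-z)\Big)k_z\,d\overline w\wedge dw .
\end{split}
\end{equation}
\end{lemma}
\begin{proof}
Consider the one-form $\chi k_z\,dw-Ne^{Nz\overline w}\,\overline\psi\,d\overline w$ in the variable $w$. For $w\ne z$ we have $\dbar k_z=-N(w-z)k_z$. By \eqref{sizes}, $\partial(e^{Nz\overline w}\overline\psi)=\mathbf{1}_\Sigma(w-z)k_z$. So the exterior derivative of the form is the integrand in the last term of \eqref{green}. Its integral over a shrinking circle around $z$ tends to $2\pi if(z)$. Now apply Stokes' theorem.
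\end{proof}

Without a cut-off the last term of \eqref{green} is absent. By \eqref{sizes}, for $w\in\overline U$ away from $z$,
\begin{equation}\label{twosizes}
\begin{split}
\big|e^{Nz\overline w}\,\overline{\psi(w)}\big|&\lesssim\exp N\big(\tfrac12|z|^2-E_z(w)\big),\\
|k_z(w)|&\lesssim\exp N\big(\tfrac12|z|^2-\tfrac12|z-w|^2-D(w)\big)=\exp N\big(\tfrac12|z|^2-E_z(w)-2D(w)\big).
\end{split}
\end{equation}
The first of these bounds is the source of the function $E_z$.

\subsection{Upper and lower bounds}\label{se:bounds}
The following proposition does not require the absence of holes.

\begin{proposition}\label{pr:local}
Let $z_0$ be a regular point at which the inequality in \eqref{cutoff} holds, and let $u$ be a subharmonic limit point of $u_N$. Then $u(z_0)\le g(z_0)-\rho(z_0)$. Equality holds if the pass $w(z_0)$ lies in $\Omega_\infty$.
\end{proposition}
\begin{proof}
We work along a subsequence on which $u_N\to u$. Put $w_0=w(z_0)$ and $\lambda=\frac12|z_0|^2-\rho(z_0)$. Near $z_0$ the functions $N^{-1}\log|f|$ converge in $L^1$ to $\widetilde u=u+H-\frac12\ell$. Since $D(z_0)=0$, we have to show that $\widetilde u(z_0)\le\lambda$, with equality if $w_0\in\Omega_\infty$.

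\emph{Step 1: localization.} Let $\kappa=|s'(w_0)|>0$, and choose $\theta$ with $|\theta|=1$ and $s'(w_0)\theta^2=\kappa$. This is the direction of steepest ascent. Let $B$ be a disc around $w_0$ as in Lemma \ref{le:Clower}, so small that $\re(s'(w)\theta^2)\ge\kappa/2$ in $B$. Let $\Gamma$ be the curve of Lemma \ref{le:loop} for $z_0$, and let $I=\{w_0+t\theta:|t|\le t_0\}$ be a segment contained in $\Gamma\cap B$.

We apply \eqref{green} and \eqref{twosizes}, first with $z=z_0$. On the closure of $\Gamma\setminus I$ we have $E_{z_0}>\rho(z_0)$. On $\Gamma\cap\Sigma$ we have $E_{z_0}+2D>\rho(z_0)$, because $D\ge0$ on $\Sigma$ and $w_0\notin\Sd$. The area integral is supported close to $\partial\Sigma$. There $\frac12|z_0-w|^2+D(w)>\rho(z_0)$ by \eqref{cutoff}, if the neighbourhood in the definition of $\chi$ is thin enough. These are strict inequalities on compact sets, so they persist for $z$ near $z_0$. Taking complex conjugates in \eqref{green} and inserting \eqref{bN}, we obtain
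\begin{equation}\label{laplace}
\overline{f(z)}=\frac N{2\pi i}\int_Ib_N(w)\,e^{-N(\Lambda(w)-\overline zw)}\,dw+O\big(e^{N(\lambda-\delta)}\big),
\end{equation}
uniformly in a fixed neighbourhood of $z_0$.

\emph{Step 2: the upper bound.} On $I$ we have $\re(\overline{z_0}w-\Lambda(w))=\frac12|z_0|^2-E_{z_0}(w)\le\lambda$. So \eqref{laplace} gives $\widetilde u(z)\le\lambda+O(|z-z_0|)$ for almost every $z$ near $z_0$. By the sub-mean value inequality, $\widetilde u(z_0)\le\lambda$.

\emph{Step 3: choice of a good point.} Suppose now that $w_0\in\Omega_\infty$. We know only that $b_N$ is of size $e^{o(N)}$, so it may oscillate and have many zeros. As in the Bloch--Zalcman rescaling method, we move to a point where it is almost maximal. Let $\eta=\kappa/8$, and let $w_N$ maximize $|b_N(w)|e^{-N\eta|w-w_0|^2}$ over $\overline B$. By Lemma \ref{le:Clower},
\[
w_N\to w_0,\qquad\log|b_N(w_N)|=o(N).
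\]
Put $\nu_N=2\eta\,\overline{(w_N-w_0)}$ and
\[
\beta_N(w)=\frac{b_N(w)}{b_N(w_N)}\,e^{-N\nu_N(w-w_N)} .
\]
Then $\beta_N(w_N)=1$, and by maximality
\begin{equation}\label{beta}
|\beta_N(w)|\le e^{N\eta|w-w_N|^2},\qquad w\in B .
\end{equation}
Define $z_N$ by $\overline{z_N}=s(w_N)-\nu_N$. Since $s(w_0)=\overline{z_0}$, we have $z_N\to z_0$.

\emph{Step 4: no cancellation.} Take $z=z_N$ in \eqref{laplace} and translate $I$ by $w_N-w_0$. By Cauchy's theorem this adds two short integrals near the endpoints of $I$, which are absorbed in the error term. Substitute $w=w_N+t\theta/\sqrt N$ and recall that $\Lambda'=s$. Up to orientation, the integral becomes
\[
\frac\theta{\sqrt N}\;b_N(w_N)\,e^{-N(\Lambda(w_N)-\overline{z_N}w_N)}\,J_N,
\]
where
\[
J_N=\int_{|t|\le t_0\sqrt N}\beta_N(w)\exp\Big(-N\big[\Lambda(w)-\Lambda(w_N)-s(w_N)(w-w_N)\big]\Big)\,dt .
\]
The factor in front of $J_N$ has modulus $e^{N\lambda+o(N)}$.

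We claim that $\liminf|J_N|>0$. The expression $N[\cdots]$ tends to $\kappa t^2/2$, and its real part is at least $\kappa t^2/4$. By \eqref{beta} the integrand is bounded by $e^{-\kappa t^2/8}$. By \eqref{beta} and Montel's theorem, any subsequence has a further subsequence along which $\beta_N(w_N+t\theta/\sqrt N)$ converges to an entire function $\beta(t)=\sum\beta^{(j)}t^j$, with $\beta^{(0)}=1$ and $|\beta(t)|\le e^{\eta|t|^2}$. Along it,
\[
J_N\longrightarrow\int_{\mathbb{R}}\beta(t)\,e^{-\kappa t^2/2}\,dt=\sqrt{\frac{2\pi}\kappa}\,\Big(1+\sum_{j\ge1}\beta^{(2j)}\,\frac{(2j-1)!!}{\kappa^j}\Big).
\]
Cauchy's estimates give $|\beta^{(2j)}|\le(e\eta/j)^j$, and $(2j-1)!!\le j^j$. So the sum has modulus at most $\sum_{j\ge1}(e/8)^j<1$. This proves the claim.

Hence $|f(z_N)|\ge e^{N\lambda-o(N)}$, and Hartogs' lemma gives $\widetilde u(z_0)\ge\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
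There are no holes, so $\Omega=\Omega_\infty$. Let $u$ be any subharmonic limit point of $u_N$. By Lemma \ref{le:outer}, $u=g$ on $\overline\Omega=\C\setminus\Si$. By Lemma \ref{le:generic} and Proposition \ref{pr:local}, $u=g-\rho$ on $\Si\setminus T$. Since $T$ has zero area, the limit point is unique. Both assertions now follow from Lemma \ref{le:outer}.
\end{proof}

\section{The mother body and strong asymptotics: proofs}\label{se:structure}

\subsection{Structure of the limiting measure}\label{se:body}
\begin{proof}[Proof of Theorem \ref{th:body}]
Let $u$ be the subharmonic limit of $u_N$. The first assertion is contained in Lemma \ref{le:outer}, and the algebraicity of $s$ in Lemma \ref{le:generic}.

At each $z\in\Si\setminus T$ the number $\rho(z)$ is one of the critical values of $E_z$. Hence $u(z)=v_i(z)-H(z)+\frac12\ell$ for some $i$. The graphs of the $v_i$ are disjoint. A subharmonic function belongs to $W^{1,1}_{\mathrm{loc}}$, so it is continuous on almost every horizontal and vertical line. The index $i$ is therefore locally constant. Thus $u$ is harmonic in $\Si\setminus T$, and
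\[
\xi=2\partial(u+H)=\xi_i=\overline{w(z)}
\]
is a branch of $s$. In $\Omega$ we have $\xi=s$.

It follows that $\mu$ is supported in $T$. It has no atoms, because $u=g-\rho$ is bounded near $\Sd$. Remove finitely many points from $T$, so that what remains is a disjoint union of open analytic arcs, across each of which the two one-sided restrictions of $u$ continue harmonically. Since $u\in W^{1,1}_{\mathrm{loc}}$, these restrictions agree on the arc. So the jump of $\nabla u$ is normal to the arc and has length $|\xi_+-\xi_-|$. This gives the formula for $d\mu$. The jump is analytic along the arc. Either it vanishes identically, or the whole arc belongs to the support.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:elbau}]
Elbau and Felder \cite{EF} show that, for small $\tau$, the measure $\sigma$ has density $1/\pi$ on a domain that shrinks to the origin as $\tau\to0$. Hence $g\to0$ locally uniformly and $\ell\to0$. Since $Q>0$ on $\Sigma\setminus\{0\}$, the set $\Sd$ shrinks to the origin as well. It has no holes, because there are no charges.

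By \eqref{E2}, $E_z\to\re V$ locally uniformly, and uniformly in $z\in\Sd$. The non-constant harmonic function $\re V$ vanishes at $0$. So there is a path from $0$ on which it is non-positive, ending at a point where it is negative. Preceding it by the segment from $z$ to $0$ shows that $\sup\rho\to0$. The right-hand side of \eqref{cutoff} is at least $\frac12\operatorname{dist}(\Sd,\partial\Sigma)^2$, which stays bounded below. So \eqref{cutoff} holds for small $\tau$.
\end{proof}

\subsection{Strong asymptotics}\label{se:strong}
\begin{proof}[Proof of Theorem \ref{th:strong}]
We use the leading order of the main theorem of Hedenmalm and Wennman \cite{HW}. It concerns weights $e^{-NQ}$ on $\C$, where $Q$ is of class $C^2$, grows fast enough, and is real-analytic and strictly subharmonic near a droplet bounded by an analytic Jordan curve. When $\Delta Q=4$ near the droplet, it gives
\begin{equation}\label{HW}
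P_n(w)=\big(r\phi'(w)\big)^{1/2}e^{N\int\log(w-y)\,d\sigma(y)}\,(1+o(1)),\qquad h_n=r\sqrt{\frac{2\pi^3}N}\,e^{N\ell}\,(1+o(1)),
\end{equation}
locally uniformly in $\Omega$. It also gives the weak convergence of $|P_n|^2\omega_N/h_n$ to the harmonic measure of $\Omega$ at infinity.

These statements apply to our weight. To see this, replace $Q$ outside a neighbourhood of $\Sd$ by a smooth function on $\C$ that exceeds $2g-\ell$ and grows quadratically. By \eqref{decay} and \eqref{pointwise}, the two norms on polynomials of degree at most $n$ agree up to a factor $1+O(e^{-\delta N})$. So the two monic orthogonal polynomials differ by $O(e^{-\delta N}h_n^{1/2})$ in norm. By \eqref{pointwise} they differ by $O(e^{N(g-\delta)})$ on compact sets.

The Cauchy transform of the harmonic measure is $\phi'/\phi$. Take $q=P_n$ in \eqref{qC}, and recall that $|P_n|^2\omega_N/h_n$ is exponentially small away from $\Sd$. We get
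\[
P_n(w)\,C_N(w)=\frac{h_n}\pi\,\frac{\phi'(w)}{\phi(w)}\,(1+o(1))
\]
locally uniformly in $\Omega$. Together with \eqref{HW}, this identifies the amplitude in \eqref{bN}:
\[
b_N(w)=\vartheta_N\sqrt{\frac{2\pi}N}\;\frac{(r\phi'(w))^{1/2}}{\phi(w)}\,(1+o(1)),
\]
where $\vartheta_N$ is a constant of modulus one.

Let $z_0\in\Si\setminus T$. For $z$ near $z_0$, the phase in \eqref{laplace} has a non-degenerate saddle near $w(z_0)$. By the proof of Theorem \ref{th:body} this saddle is the pass $w=w(z)$. The saddle point method gives
\[
|f(z)|=\frac N{2\pi}\,|b_N(w)|\sqrt{\frac{2\pi}{N|s'(w)|}}\;e^{N(|z|^2/2-\rho(z))}\,(1+o(1)),
\]
uniformly for $z$ near $z_0$. Finally, $|f|=|P_n|e^{N(|z|^2/2-g)}$ on $\Sd$.
\end{proof}

\section{Droplets with holes: proof}\label{se:holes}

The argument here is of a different kind. We show that $P_n$ satisfies a differential equation of bounded order and degree. In the limit such an equation becomes an algebraic equation for the Cauchy transform, as in the work of Bergkvist and Rullg\aa rd \cite{BR}. Measures with algebraic Cauchy transform have been studied in \cite{BBB}. We give a direct proof of the property that we need.

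\begin{proof}[Proof of Theorem \ref{th:holes}]
The assertion about the potential is part of Lemma \ref{le:outer}. We work along a subsequence on which $\mu_N\to\mu$, and write $C_\mu(z)=\int(z-y)^{-1}d\mu(y)$.

\emph{Step 1: a differential equation.} Let $A(z)=\prod_j(z-a_j)$, $L=N^{-1}(\partial+W_N'/W_N)$ and $k=2m+3$. Let $p$ and $q$ be rational functions with poles of bounded order at the charges and no other finite poles. For large $N$, integration by parts in $L^2(\omega_N)$ gives
\[
\langle Lp,q\rangle=\langle p,zq\rangle,\qquad\langle zp,q\rangle=\langle p,Lq\rangle .
\]
Since $\deg V\le2$, the $(k+1)^2$ functions $z^aL^bP_n$ with $0\le a,b\le k$ lie in the space
\[
\mathcal{A}=\{A^{-k}p:\deg p\le n+(m+2)k\}.
\]
They are orthogonal to its subspace $\mathcal{B}=\{A^kp:\deg p<n-(m+2)k\}$. Indeed, for $q\in\mathcal{B}$ we have $\langle z^aL^bP_n,q\rangle=\langle P_n,z^bL^aq\rangle$, and $z^bL^aq$ is a polynomial of degree less than $n$. The orthogonal complement of $\mathcal{B}$ in $\mathcal{A}$ has dimension $2(m+2)k+1<(k+1)^2$. So there is a relation
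\begin{equation}\label{ode}
\sum_{a,b=0}^k\alpha_{ab}\,z^aL^bP_n=0,\qquad\max_{a,b}|\alpha_{ab}|=1 .
\end{equation}
After passing to a subsequence, the coefficients converge to those of a polynomial $F(z,\xi)\ne0$.

\emph{Step 2: the algebraic equation.} The function $\xi_N=LP_n/P_n$ converges in $L^1_{\mathrm{loc}}$ to $\xi=C_\mu+2\partial H$. Let $y_1,\ldots,y_n$ be the zeros of $P_n$. For $j\ge2$,
\[
\Big(N^{-j}\sum_i|z-y_i|^{-j}\Big)^{3/(2j)}\le N^{-3/2}\sum_i|z-y_i|^{-3/2},
\]
and the right-hand side tends to $0$ in $L^1_{\mathrm{loc}}$. Hence $(N^{-1}\partial)^i\xi_N\to0$ locally in measure for every $i\ge1$. It follows that $L^bP_n/P_n\to\xi^b$ locally in measure. Dividing \eqref{ode} by $P_n$ gives $F(z,\xi(z))=0$ almost everywhere. As $2\partial H$ is rational, $C_\mu$ also satisfies a non-trivial polynomial equation.

\emph{Step 3: rectifiability.} For $h\in\C$ and $t>0$ we have
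\begin{equation}\label{weak}
\operatorname{area}\{z:|C_\mu(z+h)-C_\mu(z)|>t\}\le c\,|h|/t,
\end{equation}
where $c$ depends only on $\tau$. To prove this, suppose first that $\mu$ has a smooth density, and let $\mu_h$ be the average of its translates along the segment $[-h,0]$. The difference in \eqref{weak} equals $h\,\partial C_{\mu_h}+\overline h\,\dbar C_{\mu_h}$. Here $\dbar C_{\mu_h}=\pi\mu_h$, and $\partial C_{\mu_h}$ is a constant multiple of the Beurling transform of $\mu_h$. This transform is of weak type $(1,1)$, which gives \eqref{weak}. The general case follows by mollification.

Every point outside a certain finite set has a disc $B$ around it in which $C_\mu$ coincides almost everywhere with one of finitely many holomorphic functions $\chi_i$. Shrinking $B$, we may assume that the ranges of the $\chi_i$ are at a positive distance from one another. Put $B_i=\{z\in B:C_\mu(z)=\chi_i(z)\}$. By \eqref{weak}, translation by $h$ changes $\mathbf{1}_{B_i}$ by $O(|h|)$ in $L^1_{\mathrm{loc}}(B)$. So each $B_i$ has locally finite perimeter in $B$, and there
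\[
\pi\mu=\dbar C_\mu=\sum_i\chi_i\,\dbar\mathbf{1}_{B_i}.
\]
By De Giorgi's structure theorem \cite[Theorem 3.59]{AFP}, each measure $\dbar\mathbf{1}_{B_i}$ is carried by countably many $C^1$ arcs. Countably many such discs cover the complement of the finite set, and the theorem follows.
\end{proof}

\end{document}
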